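\documentclass[11pt,reqno]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[authoryear]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\covol}{covol}

\begin{document}

\title{Cram\'er-type Moderate Deviation for Quadratic Forms\\ beyond Esseen's Rate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:}
Let $W$ be the normalized sum of $n$ independent and identically distributed random vectors in $\IR^d$ with mean zero, identity covariance and a finite exponential moment. Let $Q$ be a symmetric matrix with eigenvalues $1=q_1\geq\dots\geq q_d>0$. We approximate $\P(|Q^{1/2}W|>x)$ by a saddlepoint integral on the whole range $0\leq x\leq\varepsilon\sqrt n$. The relative error is at most
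\[
\frac{C}{\sqrt{q_1\cdots q_{\min(d,5)}}}\Big(\frac{1+x^2}{n}\Big)^{\gamma_d},\qquad
\gamma_2=\frac23+\frac1{500},\quad \gamma_3=\frac34+\frac1{500},\quad \gamma_d=1\ \ (d\geq4),
\]
with an additional power of $\log n$ when $d=4$. This improves a theorem of Fang, Liu and Shao in the range of $x$, in the dependence on $Q$ and, for $d=2,3,4$, in the power of $n$. In these three dimensions the exponent exceeds the value $d/(d+1)$ obtained by Esseen in 1945 for the absolute error, and for $d=4$ it is optimal. No smoothness or arithmetic condition is imposed on the summands.

\medskip
\noindent{\bf AMS 2020 subject classification:} 60F05, 60F10, 62E17, 11P21

\noindent{\bf Keywords and phrases:} Change of measure, exponential sums, moderate deviations, quadratic forms, saddlepoint approximation.

\section{Introduction and Main Result}

Let $X_1,\dots,X_n$ be independent and identically distributed (i.i.d.) random vectors in $\IR^d$ with $\E X_1=0$ and $\Cov(X_1)=I_d$. Put $W=n^{-1/2}\sum_iX_i$ and let $Z\sim N(0,I_d)$. For a symmetric matrix $Q$ with eigenvalues $1=q_1\geq\dots\geq q_d>0$, consider
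\begin{equation}\label{kol}
\sup_{x\geq0}\big|\P(|Q^{1/2}W|>x)-\P(|Q^{1/2}Z|>x)\big|.
\end{equation}
For $d=1$ the Berry--Esseen rate $n^{-1/2}$ is the best possible. In higher dimensions the curvature of the ellipsoid helps. Assuming four moments, \citet{Es} obtained the rate $n^{-d/(d+1)}$. The optimal rate $1/n$ was reached by \citet{BG} for $d\geq9$, and by \citet{GZ} for $d\geq5$ with a factor $1/\det(Q^{1/2})$. Recently \citet{NSSU} proved a bound of order $1/n$ that involves neither $d$ nor the small eigenvalues, provided that $\tr Q^2\geq6$ and that $\tr Q$ is comparable to $\tr Q^2$. In dimensions $2,3,4$, better exponents than Esseen's are known for particular lattice laws; see, for example, \citet{AZU} for the trinomial law. We know of no improvement for general summands.

Relative errors are studied under the condition
\begin{equation}\label{mgf}
\E e^{t_0|X_1|}\leq c_0<\infty\quad\text{for some }t_0>0.
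\end{equation}
The one-dimensional theory begins with \citet{Cr}. For balls in $\IR^d$, \citet{vB} gave an approximation, containing a Cram\'er series, with relative error $O((1+x)/\sqrt n)$ for $x\leq\varepsilon\sqrt n$. Saddlepoint approximations with relative error $O(1/n)$ are available for related statistics under smoothness conditions on the summands; see \citet{KR}. Without such conditions, the first rate faster than $n^{-1/2}$ is due to \citet*{FLS}. They showed that, for $0\leq x\leq\varepsilon n^{1/6}$,
\begin{equation}\label{fls}
\left|\frac{\P(|Q^{1/2}W|>x)}{\P(|Q^{1/2}Z|>x)}-1\right|
\leq\frac{C}{\det(Q^{1/2})}\Big(\frac{1+x^3}{n^{d/(d+1)}}1_{\{d\leq4\}}+\frac{1+x^5}{n}1_{\{d\geq5\}}\Big)+\frac{Cx^6}n .
\end{equation}

The bound \eqref{fls} has three limitations. It keeps Esseen's exponent for $d\leq4$, it covers a much shorter range than von Bahr's theorem, and it deteriorates when any one eigenvalue is small. We address all three.

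To pass $x=n^{1/6}$, the normal tail must be corrected. Let $\Gamma^*$ be the Legendre transform of $\Gamma(h)=\log\E e^{\ip h{X_1}}$. By \eqref{mgf} and the inverse function theorem, we can fix $r_0=r_0(d,t_0,c_0)>0$ such that, on the closed ball $B(0,r_0)$, the function $\Gamma^*$ is smooth, its derivatives up to order four are bounded in terms of $d,t_0,c_0$, and
\[
|\nabla\Gamma^*|\leq t_0/2,\qquad \tfrac12I_d\leq\nabla^2\Gamma^*\leq2I_d .
\]
Put $V(y)=n\Gamma^*(y/\sqrt n)$. The saddlepoint density (cf.\ \citealp{Da}) and its tail integral are
\[
g_n(y)=(2\pi)^{-d/2}\sqrt{\det\nabla^2V(y)}\;e^{-V(y)},\qquad
\Psi_n(x)=\int_{|Q^{1/2}y|>x,\ |y|\leq r_0\sqrt n}g_n(y)\,dy .
\]
Finally, let $k=\min(d,5)$, $\kappa=(q_1\cdots q_k)^{-1/2}$, and
\[
\delta_n(x)=\begin{cases}
(1+x)/\sqrt n,&d=1,\\[2pt]
\big((1+x)^2/n\big)^{\frac d{d+1}+\frac1{500}},&d=2,3,\\[2pt]
(1+x)\log^{17}(2n)/n+(1+x)^2/n,&d=4,\\[2pt]
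(1+x)/n+\big((1+x)^2/n\big)^{5/4},&d\geq5.
\end{cases}
\]

\begin{theorem}\label{t1}
Let $X_1,\dots,X_n$ be i.i.d.\ in $\IR^d$ with $\E X_1=0$, $\Cov(X_1)=I_d$ and \eqref{mgf}. Let $Q$ be symmetric with eigenvalues $1=q_1\geq\dots\geq q_d>0$. There are $\varepsilon,C>0$, depending only on $d,t_0,c_0$, such that
\begin{equation}\label{main}
\left|\frac{\P(|Q^{1/2}W|>x)}{\Psi_n(x)}-1\right|\leq C\kappa\,\delta_n(x)\qquad\text{for }0\leq x\leq\varepsilon\sqrt n .
\end{equation}
\end{theorem}

\begin{corollary}\label{c1}
In the same setting,
\begin{equation}\label{gauss}
\left|\frac{\P(|Q^{1/2}W|>x)}{\P(|Q^{1/2}Z|>x)}-1\right|\leq C\Big(\kappa\,\delta_n(x)+\frac{x^6}n\Big)\qquad\text{for }0\leq x\leq\varepsilon n^{1/6},
\end{equation}
and the distance \eqref{kol} is at most $C\kappa\,\delta_n(0)$. If all third moments of $X_1$ vanish, then \eqref{gauss} holds for $x\leq\varepsilon n^{1/4}$ with $x^4/n$ in place of $x^6/n$.
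\end{corollary}

\begin{remark}
Since $\kappa\leq1/\det(Q^{1/2})$, the bound \eqref{gauss} implies \eqref{fls} for all $d$, $Q$ and $x$. For bounded $x$ and $d=2,3,4$, the rates $n^{-2/3}$, $n^{-3/4}$ and $n^{-4/5}$ become
\[
n^{-2/3-1/500},\qquad n^{-3/4-1/500}\qquad\text{and}\qquad n^{-1}\log^{17}n .
\]
For $d\geq6$ the eigenvalues $q_6,\dots,q_d$ no longer appear. Note that our bound on \eqref{kol} assumes \eqref{mgf}, whereas the absolute bounds quoted above need only four moments.
\end{remark}

\begin{remark}
Take $Q=I_d$ and let $X_1$ have independent Rademacher coordinates. Then $n|W|^2$ is an integer, so $|W|$ has an atom of mass at least $c/n$ in $[0,\sqrt{2d}]$. As $\Psi_n$ is continuous, the power of $n$ in \eqref{main} at bounded $x$ is optimal for every $d\geq4$. For $d=4$ this example also shows that some unbounded factor must accompany $1/n$ \citep[Section~3]{NSSU}. We do not claim that the numbers $1/500$ and $17$, or the powers of $x$ in $\delta_n$, are optimal. Finding the exact rate for $d=2$ would solve the circle problem \citep[Section~1]{GZ}.
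\end{remark}

Section~\ref{s2} reduces Theorem~\ref{t1} to a local estimate. Section~\ref{s3} derives that estimate from four lemmas, which are proved in Section~\ref{s4}. Corollary~\ref{c1} is proved in the Appendix.

Below, $c$, $C$, $\varepsilon$ and the constants in $O(\cdot)$ are positive, depend only on $d,t_0,c_0$, and may change from line to line. We write $\hat G(\zeta)=\int G(z)e^{-i\ip\zeta z}dz$.

\section{A Local Change of Measure}\label{s2}

After a rotation, $Q$ is diagonal with entries $q_1,\dots,q_d$. Write $D=Q^{1/2}$, $Q[y]=\ip{Qy}y$ and $R=\sqrt n$.

\paragraph{Proof Strategy.}
Like \citet{vB}, we tilt separately near each point $b$. Like \citet*{FLS}, we arrange that the rapidly varying part of the likelihood ratio is a function of $Q[W]$. A smooth partition of unity lets us do both. It remains to bound the error of a two-term Edgeworth expansion on a distant ellipsoid, in the presence of a smooth weight. For $d\geq4$ we adapt the method of \citet{GZ}, which we extend to the critical dimension four. For $d=2,3$ we use a dichotomy. If the characteristic function of a summand is rarely close to one in modulus, Esseen's argument already gives a better bound. Otherwise this function has a very accurate almost period, along which van der Corput's method produces cancellation.

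\medskip
Let $|b|+2\leq r_0R$ and $v=\nabla V(b)$. Let $Y,Y_1,\dots,Y_n$ be i.i.d.\ with the law of $X_1-b/R$ under $e^{\ip v{X_1}/R-\Gamma(v/R)}d\P$. Then
\[
\E Y=0,\qquad \Sigma:=\Cov(Y)=(\nabla^2V(b))^{-1},\qquad \tfrac12I_d\leq\Sigma\leq2I_d,\qquad \E|Y|^4\leq C.
\]
Let $S=\sum_iY_i$ and let $\mu$ be the law of $S/R$. With $\phi_\Sigma$ the density of $N(0,\Sigma)$, the Edgeworth density of $\mu$ is
\[
\omega(z)=\phi_\Sigma(z)\Big(1+\frac1{6R}\E\big[\ip{\Sigma^{-1}z}Y^3-3\ip{\Sigma^{-1}Y}Y\ip{\Sigma^{-1}z}Y\big]\Big).
\]
For $|z|\leq2$ we have
\begin{equation}\label{tilt}
\P(W\in b+dz)=e^{-V(b)-\ip vz}\mu(dz),\qquad
g_n(b+z)=e^{-V(b)-\ip vz}\big(\omega(z)+O(1/n)\big).
\end{equation}
The first identity restates the tilt. The second is Taylor's formula, because $\nabla^4V=O(1/n)$ and
\[
\partial_z^3V(b)=-R^{-1}\E\ip{\Sigma^{-1}z}Y^3,\qquad
\partial_z\log\det\nabla^2V(b)=-R^{-1}\E\ip{\Sigma^{-1}Y}Y\ip{\Sigma^{-1}z}Y .
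\]

Call $u$ a \emph{weight} if it is smooth, nonnegative and supported in $B(0,2)$, and its partial derivatives of orders $0,\dots,10d$ are bounded by $1$. Define
\[
\mathcal D(b)=\sup_{u,\,\mathcal I}\left|\int u(z)1_{\{Q[b+z]\in\mathcal I\}}\big(\mu(dz)-\omega(z)dz\big)\right|,
\]
where $u$ runs over weights and $\mathcal I$ over intervals. Put $\Delta(s)=\delta_n(s)/(1+s)$. This function is nondecreasing and satisfies $1/n\leq\Delta(s)\leq(1+s)^2\Delta(0)$.

\begin{proposition}\label{p1}
Suppose that, for some $\varepsilon_1=\varepsilon_1(d,t_0,c_0)\in(0,r_0/2]$,
\begin{equation}\label{local}
\mathcal D(b)\leq C\kappa\,\Delta(|b|)\qquad\text{whenever }1+|b|\leq\varepsilon_1R .
\end{equation}
Then \eqref{main} holds.
\end{proposition}

\begin{proof}
If $R<20/\varepsilon_1$ and $\varepsilon\leq r_0/2$, then $\Psi_n(x)\geq c$ and \eqref{main} is trivial. So let $R\geq20/\varepsilon_1$. Since $|y|^2/4\leq V(y)\leq|y|^2$, integration over $B((x+1)e_1,1)$ gives
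\begin{equation}\label{low}
\Psi_n(x)\geq ce^{-2x^2}.
\end{equation}
Take a partition of unity formed by lattice translates of one smooth nonnegative function supported in a closed unit ball. Call these balls cells; they have bounded overlap. The cells not contained in $B(0,\varepsilon_1R/2)$ contribute at most $Ce^{-cn}$ to both $\P(|DW|>x)$ and $\Psi_n(x)$. By \eqref{low}, this is $O(\Psi_n(x)/n)$ when $\varepsilon$ is small.

Consider any other cell that meets $\{|Dy|>x\}$, and let $\chi$ be its partition function. Let $b$ minimize $|Dy|$ over the part of the cell where $|Dy|\geq x$. Then
\[
\chi(y)1_{\{|Dy|>x\}}=\chi(y)1_{\{|Dy|>|Db|\}}.
\]
Indeed, if $|Db|>x$, the whole cell lies in $\{|Dy|>x\}$ by connectedness, and the minimum is attained only on its boundary, where $\chi=0$.

Put $P(z)=Q[b+z]-Q[b]=Q[z]+2\ip{Qb}z$. For $0\leq\lambda\leq32$ and $v'=v-\lambda Qb$,
\[
\chi(b+z)e^{-\ip vz}=e^{-\lambda P(z)/2}\cdot\chi(b+z)e^{\lambda Q[z]/2-\ip{v'}z}.
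\]
The second factor is $Ce^{3|v'|}$ times a weight. The function $e^{-\lambda s/2}1_{\{s>0\}}$ is a mixture of indicators of intervals. By \eqref{tilt} and \eqref{local}, the contribution of the cell to $\P(|DW|>x)-\Psi_n(x)$ therefore has modulus at most
\begin{equation}\label{cell}
C\kappa\,\Delta(|b|)\,e^{-V(b)+3|v'|}.
\end{equation}

If $x<1$ or $|b|>4x$, take $\lambda=0$, so that $|v'|\leq2|b|$. The sum of \eqref{cell} over these cells is at most
\[
C\kappa\Delta(0)\sum(1+|b|)^2e^{-|b|^2/4+6|b|}\leq C\kappa\Delta(0)e^{-2x^2}\leq C\kappa\,\delta_n(x)\Psi_n(x).
\]

Now let $x\geq1$ and $|b|\leq4x$. Then $|Qb|\geq x^2/|b|\geq|b|/16$. Since $v=b+O(|b|^2/R)$, we also have $\ip v{Qb}\geq x^2-C\varepsilon x^2\geq0$. Thus we may take $\lambda=\ip v{Qb}/|Qb|^2\in[0,32]$, which makes $v'$ orthogonal to $e=Qb/|Qb|$. Consider the points
\[
z=se+z',\qquad 0<s\leq1/x,\qquad z'\perp e,\qquad \big|z'+4v'/|v'|\big|\leq1,
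\]
where $v'/|v'|$ means $0$ if $v'=0$. They fill a set of volume $c/x$. On this set, $|z|\leq6$, $P(z)>0$, and
\[
V(b+z)\leq V(b)+\ip vz+|z|^2\leq V(b)-3|v'|+44 .
\]
Hence
\[
e^{-V(b)+3|v'|}\leq Cx\int_{B(b,6)\cap\{|Dy|>x\}}g_n(y)\,dy .
\]
The balls $B(b,6)$ have bounded overlap. So the sum of \eqref{cell} over the remaining cells is at most $C\kappa x\Delta(4x)\Psi_n(x)\leq C\kappa\,\delta_n(x)\Psi_n(x)$.
\end{proof}

\section{Proof of Theorem \ref{t1}}\label{s3}

In view of Proposition~\ref{p1}, it is enough to prove the following.

\begin{proposition}\label{p2}
The bound \eqref{local} holds if $\varepsilon_1$ is sufficiently small.
\end{proposition}

Let $f(\xi)=\E e^{i\ip\xi Y}$ and $\sigma(\xi)=(1-|f(\xi)|^2)^{1/2}$, so that $|f|^n\leq e^{-n\sigma^2/2}$. The first lemma collects classical facts; estimates like \eqref{mass} go back to \citet{Es}.

\begin{lemma}\label{l1}
The function $\sigma$ is even and subadditive, and $\sigma(\xi)\leq C|\xi|$. There is a constant $c_1\in(0,1)$ such that $\sigma(\xi)\geq c|\xi|$ for $|\xi|\leq c_1$. For each fixed $\gamma>0$,
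\begin{equation}\label{mass}
\sup_{\xi_0\in\IR^d}R^d\int_{B(\xi_0,1)}e^{-\gamma n\sigma(\xi)^2}d\xi\leq C_\gamma .
\end{equation}
These statements need only $\Cov(Y)\geq I_d/4$ and $\E|Y|^4\leq C$. Moreover, fix a smooth even $\psi:\IR^d\to[0,1]$ supported in $B(0,c_1)$ and equal to $1$ on $B(0,c_1/2)$. Then, uniformly in $z$,
\begin{equation}\label{om}
\omega_0(z):=\Big(\frac R{2\pi}\Big)^d\int e^{-iR\ip\xi z}f(\xi)^n\psi(\xi)\,d\xi=\omega(z)+O(1/n).
\end{equation}
\end{lemma}

By \eqref{om}, we may replace $\omega$ by the bounded function $\omega_0$ in $\mathcal D(b)$. For smooth compactly supported $G$, Fourier inversion gives
\begin{equation}\label{high}
\int G\,d\mu-\int G\omega_0=\Big(\frac R{2\pi}\Big)^d\int\hat G(R\xi)f(\xi)^n(1-\psi(\xi))\,d\xi .
\end{equation}
The next two lemmas are used for $d\geq4$.

\begin{lemma}\label{l2}
For every weight $u$, $t\in\IR$ and $\zeta\in\IR^d$,
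\[
\left|\int u(z)e^{itQ[z]-i\ip\zeta z}dz\right|\leq C\kappa(1+|t|)^{-k/2}\Big(1+\frac{|\zeta|}{1+|t|}\Big)^{-d-3}.
\]
\end{lemma}

\begin{lemma}\label{l3}
Let $\Theta(s)=\sup_{\zeta\in\IR^d}|\E e^{isQ[S]+i\ip\zeta S}|$. Then $\int_{1/R}^1\Theta(s)\,ds/s$ is at most $C\kappa/n$ if $d\geq5$, and at most $C\kappa\log^{17}(2n)/n$ if $d=4$.
\end{lemma}

The last lemma is used for $d=2,3$, where $\kappa=1/\det D$. Let
\[
E_a=\{z:|D(b+z)|\leq a\},\qquad F_a=u1_{E_a},\qquad \theta_0=\frac{d-1}{d+1}.
\]

\begin{lemma}\label{l4}
Let $d\in\{2,3\}$ and $x=1+|Db|$, and suppose that $\rho=R/x$ exceeds a sufficiently large constant. Let $u$ be a weight, $0<a\leq3x$ and $K\geq c_1$. Let $\beta$ be smooth and supported in $\{K/2\leq|\xi|\leq2K\}$, with $|\beta|+K|\nabla\beta|\leq1$. Then
\begin{equation}\label{shell}
R^d\left|\int\hat F_a(R\xi)f(\xi)^n\beta(\xi)\,d\xi\right|\leq\frac{C\kappa}R\Big(\frac K\rho\Big)^{(d-1)/2}.
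\end{equation}
If $\rho^{\theta_0-1/125}\leq K\leq\rho^{\theta_0+1/125}$, the right side can be multiplied by $\eta=\rho^{-(d+1)/500}$.
\end{lemma}

The bound \eqref{shell} alone leads to Esseen's exponent. The improvement comes from the factor $\eta$.

\begin{proof}[Proof of Proposition \ref{p2}]
For $d=1$, the set $\{Q[b+z]\in\mathcal I\}$ is a union of at most two intervals. The Berry--Esseen theorem and integration by parts give $\mathcal D(b)\leq C/R$.

\medskip\noindent\emph{The case $d\geq4$.}
Here put $x=1+|Qb|$ and $\rho=R/x\geq1/\varepsilon_1$. On $B(0,2)$ the polynomial $P(z)=Q[z]+2\ip{Qb}z$ satisfies $|P|\leq4x$. So it suffices to consider the sets $\{P\in\mathcal I\}$ with $\mathcal I\subset[-4x,4x]$. Selberg's construction \citep{Va} gives continuous integrable functions $G^-\leq1_{\mathcal I}\leq G^+$ with $\|G^\pm-1_{\mathcal I}\|_1\leq C/n$ and with $\hat G^\pm$ supported in $[-n,n]$. In particular, $|\hat G^\pm(t)|\leq C\min(x,1/|t|)$.

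The image under $P$ of Lebesgue measure on $B(0,2)$ has density at most $C/\sqrt{q_1q_2}\leq C\kappa$, as one sees by integrating first over $z_1,z_2$. Thus the quantity to be estimated is at most
\begin{equation}\label{smooth}
\frac{C\kappa}n+C\int_{-n}^n\min(x,1/|t|)\,|\varphi(t)|\,dt,\qquad
\varphi(t)=\int ue^{itP}(d\mu-\omega_0\,dz).
\end{equation}
By \eqref{high} and Lemma~\ref{l2},
\begin{equation}\label{phi}
|\varphi(t)|\leq\frac{C\kappa R^d}{(1+|t|)^{k/2}}\int_{|\xi|\geq c_1/2}|f(\xi)|^n\Big(1+\frac{|R\xi-2tQb|}{1+|t|}\Big)^{-d-3}d\xi .
\end{equation}
For $|t|\leq1$ we have $|R\xi-2tQb|\geq R|\xi|/2$ in this integral. By \eqref{mass}, these $t$ contribute at most $C\kappa xR^{-d-3}\leq C\kappa/n$ to \eqref{smooth}.

Next let $T\in[1,R]$ be a power of two, and let $\mathcal L=\{2tQb/R:|t|\leq2T\}$. This segment lies in $B(0,4T/\rho)$, and
\[
\frac1T\int_{|t|\leq2T}\Big(1+\frac{|R\xi-2tQb|}T\Big)^{-d-3}dt\leq\frac Cx\Big(1+\frac RT\dist(\xi,\mathcal L)\Big)^{-d-1}.
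\]
Integrate the last power against $R^d|f|^n$ over $|\xi|\geq c_1/2$. By \eqref{mass}, the result is at most $C(1+T/\rho)$. If $T\leq c_1\rho/16$, then $\dist(\xi,\mathcal L)\geq|\xi|/2$, and the result is at most $C(T/R)^{d+1}$. Since $1<k/2<3$, the range $1\leq|t|\leq R$ contributes at most
\[
\frac{C\kappa}x\sum_TT^{-k/2}\min\{T/\rho,(T/\rho)^3\}\leq\frac{C\kappa}x\rho^{-k/2}=C\kappa x^{k/2-1}n^{-k/4}.
\]

For $R\leq|t|\leq n$ we treat $\mu$ and $\omega_0$ separately. Writing $u$ as a Fourier integral gives $|\int ue^{itP}d\mu|\leq C\Theta(|t|/n)$. The definition of $\omega_0$, Lemma~\ref{l2} and \eqref{mass} give $|\int ue^{itP}\omega_0|\leq C\kappa|t|^{-k/2}$. This range therefore contributes at most $C\kappa/n+C\int_{1/R}^1\Theta(s)\,ds/s$. Lemma~\ref{l3} and $x\leq1+|b|$ now yield \eqref{local}.

\medskip\noindent\emph{The case $d=2,3$.}
Let $x,\rho,\eta$ be as in Lemma~\ref{l4}, so that $\rho\geq1/\varepsilon_1$. Put $\theta=\theta_0+1/250$ and $\delta=R^{-1}\rho^{-\theta}$. Then $\delta=\Delta(|Db|)\leq\Delta(|b|)$. Since $E_{x+1}\supset B(0,2)$, taking differences and limits reduces \eqref{local} to
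\begin{equation}\label{goal}
\left|\int F_a\,d\mu-\int F_a\omega_0\right|\leq C\kappa\delta,\qquad 0\leq a\leq x+1 .
\end{equation}
Fix a smooth probability density $\nu$ supported in $B(0,1)$, and let $\nu_\delta=\delta^{-d}\nu(\cdot/\delta)$. As $\|D\|=1$,
\[
F_{a-\delta}*\nu_\delta-C\delta\leq F_a\leq F_{a+\delta}*\nu_\delta+C\delta .
\]
We use the standard bound, valid for every convex set $\mathcal C$ and all $t,r>0$,
\begin{equation}\label{convex}
\operatorname{Vol}\{z\in B(0,r):\dist(z,\partial\mathcal C)\leq t\}\leq Ctr^{d-1}.
\end{equation}
The set $E_{a+2\delta}\setminus E_{a-2\delta}$ lies within $4\delta/\sqrt{q_d}\leq4\kappa\delta$ of $\partial E_{a+2\delta}$. Off this set, $F_{a\pm\delta}*\nu_\delta-F_a=O(\delta)$. Hence $\|F_{a\pm\delta}*\nu_\delta-F_a\|_1\leq C\kappa\delta$.

It remains to bound \eqref{high} for $G=F_{a\pm\delta}*\nu_\delta$. Here $\hat G(R\xi)=\hat F_{a\pm\delta}(R\xi)\hat\nu(\xi/\rho^\theta)$. Write $1-\psi(\xi)=\sum_{j\geq0}(\psi(2^{-j-1}\xi)-\psi(2^{-j}\xi))$, and apply Lemma~\ref{l4} to the $j$th term with $K=2^jc_1$. As $\hat\nu$ is a Schwartz function, this term is at most
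\[
\frac{C\kappa}R\Big(\frac K\rho\Big)^{(d-1)/2}\Big(1+\frac K{\rho^\theta}\Big)^{-3},
\]
with the extra factor $\eta$ when $\rho^{\theta_0-1/125}\leq K\leq\rho^{\theta_0+1/125}$. Apart from the factor $C\kappa/R$, the sums over $K$ below, inside and above this range are respectively at most
\[
\rho^{-\theta_0-(d-1)/250},\qquad \eta\,\rho^{(\theta-1)(d-1)/2},\qquad \rho^{-1/125}\rho^{(\theta-1)(d-1)/2}.
\]
The middle expression equals $\rho^{-\theta}$ and the other two are no larger. This proves \eqref{goal}.
\end{proof}

\section{Proofs of Lemmas}\label{s4}

\begin{proof}[Proof of Lemma \ref{l1}]
Let $Y'$ be an independent copy of $Y$. Then
\begin{equation}\label{sig}
\sigma(\xi)^2=\E\big(1-\cos\ip\xi{Y-Y'}\big)=\tfrac12\E\big|e^{i\ip\xi{Y-Y'}}-1\big|^2 .
\end{equation}
Minkowski's inequality gives subadditivity. The two bounds on $\sigma$ follow from $t^2/2-t^4/24\leq1-\cos t\leq t^2/2$.

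The function $e^{-\gamma n\sigma^2}$ is a compound Poisson characteristic function, and $w(\xi)=\prod_j(1-\sqrt d\,|\xi_j|/c_1)_+$ has a nonnegative Fourier transform. By Parseval's formula,
\[
\int e^{-\gamma n\sigma(\xi)^2}w(\xi-\xi_0)\,d\xi\leq\int e^{-\gamma n\sigma(\xi)^2}w(\xi)\,d\xi\leq C_\gamma R^{-d}.
\]
Covering a unit ball by boundedly many small cubes gives \eqref{mass}.

Finally, if $c_1$ is small, Taylor expansion of $\log f$ gives, for $|\zeta|\leq c_1R$,
\[
\Big|f(\zeta/R)^n-e^{-\ip{\Sigma\zeta}\zeta/2}\Big(1-\frac{i\,\E\ip\zeta Y^3}{6R}\Big)\Big|\leq\frac Cn(|\zeta|^4+|\zeta|^6)e^{-|\zeta|^2/8}.
\]
The subtracted function is $\hat\omega(-\zeta)$, and the integral of its modulus over $|\zeta|\geq c_1R/2$ is $O(1/n)$. This proves \eqref{om}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l2}]
Write $u(z)=e^{-|z|^2}u_1(z)$ and express $u_1$ as a Fourier integral. Evaluating the Gaussian integral in $z$ gives the bound
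\[
C\|\hat u_1\|_1\prod_j(1+t^2q_j^2)^{-1/4}\leq C\kappa(1+|t|)^{-k/2}.
\]
This uses only the support of $u$ and $d+1$ of its derivatives. By integration by parts, multiplying the integral by $i\zeta_j$ amounts to replacing $u$ by $\partial_ju+2itq_jz_ju$. Doing this $d+3$ times gives the remaining factor.
\end{proof}

For Lemma~\ref{l3} we need a mean value bound on lattices. For a lattice $\Lambda\subset\IR^k\times\IR^k$, let $\alpha_j(\Lambda)$ be the maximum of $1/\covol(\Lambda')$ over subgroups $\Lambda'$ of rank $j$, the covolume being taken in the span of $\Lambda'$. Put $\alpha_0=1$ and $\alpha=\max_{0\leq j\leq2k}\alpha_j$. Real $2\times2$ matrices act on $\IR^k\times\IR^k$ as block matrices. Let
\[
\mathsf a_L=\begin{pmatrix}L&0\\0&1/L\end{pmatrix},\quad
\mathsf u_s=\begin{pmatrix}1&-s\\0&1\end{pmatrix},\quad
\mathsf r_\vartheta=\begin{pmatrix}\cos\vartheta&-\sin\vartheta\\\sin\vartheta&\cos\vartheta\end{pmatrix},
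\]
and, for a function $F$ on lattices, let $\mathcal M_LF(\Lambda)=\frac1{2\pi}\int_0^{2\pi}F(\mathsf a_L\mathsf r_\vartheta\Lambda)\,d\vartheta$.

\begin{lemma}\label{l5}
Let $m_5(L)=L^{1/2}$ and $m_4(L)=\log^{16}(2L)$. For $k\in\{4,5\}$, $L\geq1$ and every lattice $\Lambda\subset\IR^{2k}$,
\[
\mathcal M_L(\alpha^{1/2})(\Lambda)\leq Cm_k(L)\,\alpha(\Lambda)^{1/2}.
\]
\end{lemma}

\begin{proof}
Theorem 5.12 of \citet{BGHM} states that $\mathcal M_L(\alpha^p)\leq C(p,k)L^{pk-2}\alpha^p$ on all lattices whenever $pk>2$. This settles $k=5$. The case $k=4$ is the excluded endpoint. We treat it with the same scheme of inequalities and the weights of \citet{EMM}.

For fixed $\Lambda$, functions such as $g\mapsto\alpha_j(g\Lambda)$ are defined on the hyperbolic plane $\mathrm{SO}(2)\backslash\mathrm{SL}_2(\IR)$. There $\mathcal M_L$ is the mean over a circle of radius $2\log L$.

We first show that $\covol(g\Lambda')^{-1/2}$ is superharmonic for every subgroup $\Lambda'$. By homogeneity it suffices to work at $g=I$. Let $\Pi$ be the orthogonal projection onto the span of $\Lambda'$. Let $\mathsf h_1=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ and $\mathsf h_2=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, so that $e^{s\mathsf h_1/2}$ and $e^{s\mathsf h_2/2}$ are orthogonal geodesics of unit speed. Up to an additive constant, $l_i(s)=\log\covol(e^{s\mathsf h_i/2}\Lambda')$ is half the log-determinant of $\cosh s+\sinh s\,\Pi\mathsf h_i\Pi$ on that span. Thus, at $s=0$,
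\[
l_i'=\tfrac12\tr(\Pi\mathsf h_i),\qquad
l_i''=\tfrac12\big(\tr\Pi-\tr(\Pi\mathsf h_i\Pi\mathsf h_i)\big)=\tfrac14\|\Pi-\mathsf h_i\Pi\mathsf h_i\|_{HS}^2 .
\]
Since $\mathsf h_2\mathsf h_1\mathsf h_2=-\mathsf h_1$, we have $4l_1'=\tr((\Pi-\mathsf h_2\Pi\mathsf h_2)\mathsf h_1)$. On $\IR^8$ we have $\|\mathsf h_1\|_{HS}^2=8$, so the Cauchy--Schwarz inequality gives $(l_1')^2\leq2l_2''$. Likewise $(l_2')^2\leq2l_1''$. Therefore $\sum_i((l_i')^2/4-l_i''/2)\leq0$, which is the claim.

Next let $0<j<8$ and let $\Lambda'$ attain $\alpha_j(\Lambda)$. The matrices $\mathsf a_2\mathsf r_\vartheta$ change covolumes by a factor of at most $2^8$. Suppose every other primitive subgroup of rank $j$ has covolume above $2^{16}\covol(\Lambda')$. Then $\Lambda'$ remains extremal under these matrices, and superharmonicity gives $\mathcal M_2(\alpha_j^{1/2})\leq\alpha_j^{1/2}$ at $\Lambda$. Otherwise let $\Lambda''$ be a competing primitive subgroup. By \citet[Lemma 5.6]{EMM},
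\[
\covol(\Lambda'\cap\Lambda'')\,\covol\big(\Lambda\cap\operatorname{span}(\Lambda',\Lambda'')\big)\leq\covol(\Lambda')\covol(\Lambda''),
\]
so $\alpha_j^2\leq C\alpha_{j-i}\alpha_{j+i}$ for some $i\geq1$. In both cases,
\[
\mathcal M_2(\alpha_j^{1/2})\leq\alpha_j^{1/2}+C\max_{1\leq i\leq\min(j,8-j)}(\alpha_{j-i}\alpha_{j+i})^{1/4}.
\]
The functions $\alpha_0$ and $\alpha_8$ are invariant. For $0<\epsilon\leq1$ put $F=\sum_{j=0}^8\epsilon^{j(8-j)}\alpha_j^{1/2}$. The exponent $j(8-j)$ exceeds the average of its values at $j\pm i$ by $i^2$. Hence $\mathcal M_2F\leq(1+C\epsilon)F$.

Let $(z_m)$ be the random walk in the upper half-plane that starts at $\sqrt{-1}$, the point representing $\Lambda$, and takes steps of length $2\log2$ in uniform directions. Let $\tau$ be the first time its distance from $z_0$ is at least $2\log L$. The function $\operatorname{Im}z$ is harmonic, so strict concavity and homogeneity give $\E\sqrt{\operatorname{Im}z_m}=\gamma^m$ for an absolute constant $\gamma<1$. On $\{\tau>m\}$ we have $\operatorname{Im}z_m\geq L^{-2}$, whence $\P(\tau>m)\leq L\gamma^m$. Choose an integer $1\leq m_0\leq C\log(2L)$ with $\P(\tau\leq m_0)\geq1/2$, and set $\epsilon=1/m_0$.

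Optional stopping for the supermartingale $(1+C\epsilon)^{-m}F(z_m)$ gives
\[
\E[F(z_\tau);\tau\leq m_0]\leq CF(\Lambda).
\]
On $\{\tau\leq m_0\}$ the law of $z_\tau$ is invariant under rotations about $z_0$, and the overshoot is bounded. Also $\log F$ is Lipschitz, uniformly in $\epsilon$. So the left side is at least $c\mathcal M_LF(\Lambda)$. The bounds $\epsilon^{16}\alpha^{1/2}\leq F\leq9\alpha^{1/2}$ finish the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l3}]
The symmetrization and discretization below are versions of those of \citet{Go} and \citet{BG}, and the passage to $\alpha$ follows \citet{GZ}. Working with only a few directions is also a feature of \citet{NSSU}, who use six. We may assume that $n$ is large.

\emph{Step 1: symmetrization.}
Fix a small constant $c_2>0$. Let $\tilde Y$ be the difference of two independent copies of $Y_1+\dots+Y_m$. By the multivariate Berry--Esseen theorem, there are constants $m$ and $p>0$ such that $\tilde Y$ falls in each of the disjoint balls $\sqrt m\,B(e_a,c_2)$, $1\leq a\leq k$, with probability at least $p$. Let $\pi_0$ be the law of a $d\times k$ matrix with independent columns, the $a$th being $\tilde Y$ conditioned on the $a$th ball.

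Put $n'=\lfloor n/m\rfloor$ and $\ell=pn'/16$. For a law $\pi_1$ on $d\times k$ matrices, let $N_{\pi_1}$ be the compound Poisson vector with
\[
\E e^{i\ip y{N_{\pi_1}}}=\exp\Big(-\ell\int\sum_{a=1}^k(1-\cos\ip y{Ue_a})\,\pi_1(dU)\Big).
\]
Define $\Phi_s(\pi_1,\pi_2)=\E e^{4is\ip{QN_{\pi_1}}{N'_{\pi_2}}}>0$, where the two vectors are independent.

Group the summands of $S$ into blocks of length $m$, and realize each block sum as a fair choice between two independent copies. In law, $S=S_0+\sum_{j\leq n'}\epsilon_jv_j$. Here the $2v_j$ are i.i.d.\ copies of $\tilde Y$, and the random signs $\epsilon_j$ are independent of $(S_0,v_1,\dots,v_{n'})$. Since $|\cos t|\leq1-(1-\cos2t)/4$, any set $\mathcal J$ of at least $n'/4$ indices satisfies
\begin{equation}\label{cos}
\E\prod_{j\in\mathcal J}|\cos\ip y{v_j}|\leq\E e^{i\ip y{N_{\pi_0}}},\qquad y\in\IR^d .
\end{equation}
Condition on $(S_0,v_1,\dots,v_{n'})$, apply Jensen's inequality, and expand the squared modulus with a second set of signs. Let $\mathcal J$ be the set where the two sign vectors differ, and let $S_{\mathcal J}=\sum_{j\in\mathcal J}\epsilon_jv_j$. The two copies of $S$ have difference $2S_{\mathcal J}$ and sum $2S_0+2S_{\mathcal J^c}$. Averaging over the signs outside $\mathcal J$ gives
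\[
\Theta(s)^2\leq\E\prod_{j\notin\mathcal J}|\cos(4s\ip{QS_{\mathcal J}}{v_j})| .
\]
Except with probability $Ce^{-cn}$, both $\mathcal J$ and $\mathcal J^c$ have at least $n'/4$ elements. Apply \eqref{cos} to $\mathcal J^c$, average over the signs in $\mathcal J$, and apply \eqref{cos} to $\mathcal J$. This gives $\Theta(s)^2\leq\Phi_s(\pi_0,\pi_0)+Ce^{-cn}$.

By H\"older's inequality, $\log\Phi_s$ is convex in each argument, and hence so is $\Phi_s^{1/2}$. Identifying a matrix with the point mass at it, we obtain
\begin{equation}\label{mix}
\Theta(s)\leq\iint\Phi_s(U,U')^{1/2}\,\pi_0(dU)\,\pi_0(dU')+Ce^{-cn}.
\end{equation}

\emph{Step 2: a lattice.}
Fix $U,U'$ in the support of $\pi_0$ and put $A=\frac2\pi U^TQU'$. Then $\|A\|\leq C$. Every product of $k$ of the eigenvalues of $Q$ is at most $\kappa^{-2}$. So the Cauchy--Binet formula gives $\det(U^TQU')=m^k\kappa^{-2}(1+O(c_2))$, and $\det A\geq c\kappa^{-2}$ if $c_2$ is small.

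We have $N_U=U\zeta$ in law, where $\zeta\in\IZ^k$ has independent coordinates with characteristic function $e^{-\ell(1-\cos t)}$. Fourier inversion and symmetry give
\[
e^{|j|/R}\,\P(\zeta_1=j)\leq\frac1{2\pi}\int_{-\pi}^\pi e^{\ell(\cosh(1/R)\cos t-1)}dt\leq\frac CR .
\]
Also $e^{-\ell(1-\cos2\pi t)}\leq Ce^{-R\dist(t,\IZ)}$. With $\Lambda=\IZ^k\times A\IZ^k$, it follows that
\begin{equation}\label{theta}
\begin{split}
\Phi_s(U,U')&=\E\prod_{a=1}^ke^{-\ell(1-\cos(2\pi s(A\zeta)_a))}
\leq CR^{-k}\sum_{j,j'\in\IZ^k}e^{-|j|/R-R|j'-sAj|}\\
&\leq CR^{-k}\sum_{w\in\mathsf a_R\mathsf u_s\Lambda}e^{-c|w|}\leq CR^{-k}\alpha(\mathsf a_R\mathsf u_s\Lambda).
\end{split}
\end{equation}
In the last step we used the fact that a lattice with successive minima $\lambda_i$ has at most $C\prod_i(1+r/\lambda_i)\leq C(1+r)^{2k}\alpha$ points in $B(0,r)$.

\emph{Step 3: averaging.}
Let $1/R\leq s_0\leq1$ and $s=s_0+ts_0^2$ with $0\leq t\leq1$. Then
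\[
\mathsf a_R\mathsf u_s=\mathsf a_{Rs_0}\mathsf u_t\,\mathsf a_{1/s_0}\mathsf u_{s_0},\qquad
\begin{pmatrix}1&0\\s_0&1\end{pmatrix}\mathsf a_{1/s_0}\mathsf u_{s_0}\Lambda=\{(j'/s_0-Aj,\,j'):j,j'\in\IZ^k\}.
\]
Take any subgroup of the last lattice. Its covolume is at least the product of the covolumes of its intersection with $\IR^k\times\{0\}$ and of its projection to the second factor. The intersection is a subgroup of $A\IZ^k$, so its covolume is at least $c\det A$. The projection is a subgroup of $\IZ^k$, so its covolume is at least $1$. Therefore $\alpha(\mathsf a_{1/s_0}\mathsf u_{s_0}\Lambda)\leq C\kappa^2$.

For $t=\tan\vartheta$ we have $\mathsf u_t=g\mathsf r_\vartheta$ with $g$ bounded and lower triangular, and $\mathsf a_Lg\mathsf a_L^{-1}$ is bounded for $L\geq1$. Lemma~\ref{l5} thus gives
\[
s_0^{-2}\int_{s_0}^{s_0+s_0^2}\alpha(\mathsf a_R\mathsf u_s\Lambda)^{1/2}ds\leq C\kappa\,m_k(Rs_0).
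\]
Cover $[1/R,1]$ by consecutive intervals of this form. By \eqref{mix} and \eqref{theta},
\[
\int_{1/R}^1\Theta(s)\frac{ds}s\leq C\kappa R^{-k/2}\int_{1/R}^2m_k(Rs)\frac{ds}s+\frac Cn ,
\]
which is the required bound for both $k=4$ and $k=5$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l4}]
Write $F=F_a$, $E=E_a$ and $M=\kappa x^{(d-1)/2}(RK)^{-(d+1)/2}$. The right side of \eqref{shell} is $CMK^d$.

\emph{Step 1: the basic bound.}
We have $\hat F=(2\pi)^{-d}\,\hat u*\hat1_E$ and
\begin{equation}\label{bessel}
\hat1_E(\zeta)=\kappa e^{i\ip\zeta b}\Big(\frac{2\pi a}{|D^{-1}\zeta|}\Big)^{d/2}J_{d/2}(a|D^{-1}\zeta|).
\end{equation}
The Bessel function satisfies $|J_{d/2}(t)|\leq Ct^{-1/2}$ and, for $t\geq1$,
\begin{equation}\label{asym}
J_{d/2}(t)=\sqrt{2/(\pi t)}\,\cos(t-(d+1)\pi/4)+O(t^{-3/2}).
\end{equation}
Also $|\hat1_E|\leq C\kappa a^d$ and $a\leq3R$. Split $\int\hat u(\vartheta)\hat1_E(\zeta-\vartheta)\,d\vartheta$ at $|\vartheta|=|\zeta|/2$ to get
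\begin{equation}\label{basic}
|\hat F(\zeta)|\leq C\kappa a^{(d-1)/2}|\zeta|^{-(d+1)/2},\qquad|\zeta|\geq c_1R/4 .
\end{equation}
This uses only the support of $u$ and $2d+1$ of its derivatives. Together with \eqref{mass}, it proves \eqref{shell}.

From now on $\rho^{\theta_0-1/125}\leq K\leq\rho^{\theta_0+1/125}$. Then $\eta$ is small, $\eta^4K$ is large, and $K/\eta\leq R$. We must bound the left side of \eqref{shell} by $C\eta MK^d$. Since $\int_{|\vartheta|>R}|\hat u|\leq CR^{-9d}$, for $K/4\leq|\xi|\leq4K$ we have
\begin{equation}\label{trunc}
\hat F(R\xi)=(2\pi)^{-d}\int_{|\vartheta|\leq R}\hat u(\vartheta)\hat1_E(R\xi-\vartheta)\,d\vartheta+O(\eta M).
\end{equation}

\emph{Step 2: three easy cases.}
If $a\leq\eta^2x$, then \eqref{basic} already contains the factor $\eta$. By \eqref{mass}, we are also done if, for some unit vector $e$,
\begin{equation}\label{slab}
|\hat F(R\xi)|\leq CM\Big(\eta+\Big(1+\frac{|\ip\xi e|}{\eta K}\Big)^{-3/2}\Big)\quad\text{on the support of }\beta .
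\end{equation}
If $\sqrt{q_d}\leq\eta$, then $|D^{-1}(\xi-\vartheta/R)|\geq c(K+|\xi_d|/\eta)$ for $|\vartheta|\leq R$. So \eqref{bessel} and \eqref{trunc} give \eqref{slab} with $e=e_d$.

If $|Qb|\geq1/\eta$, let $e'=Qb/|Qb|$ and let $e$ be a unit vector orthogonal to $e'$. The vector field
\[
\mathcal X(z)=\ip{Q(b+z)}{e'}e-\ip{Q(b+z)}ee'=|Qb|e+\mathcal X_0(z)
\]
is divergence free and tangent to $\partial E$, and $\mathcal X_0$ is linear with bounded coefficients. The divergence theorem gives
\[
i|Qb|\ip\zeta e\int_Eue^{-i\ip\zeta z}dz=\int_E\big(\ip{\mathcal X}{\nabla u}-i\ip\zeta{\mathcal X_0}u\big)e^{-i\ip\zeta z}dz .
\]
For $\zeta=R\xi$, the new amplitude and its derivatives are $O(RK)$. Use this identity twice and then apply \eqref{basic}. The result is $|\hat F(R\xi)|\leq CM(\eta K/|\ip\xi e|)^2$, and \eqref{slab} follows again.

We may therefore assume that $a>\eta^2x$, $\sqrt{q_d}>\eta$ and $|Qb|<1/\eta$. Then $x\leq2\eta^{-2}$. Since $xR=\rho x^2$,
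\begin{equation}\label{range}
\eta^2\rho\leq aR\leq C\eta^{-4}\rho,\qquad\|D^{-1}\|\leq1/\eta .
\end{equation}

\emph{Step 3: an almost period.}
This step uses sums of level sets of $|f|$, an idea familiar from \citet{Ha}. Let $\tau=\eta^{-1/2}/R$ and $\mathcal G=\{|\xi|\leq2K:\sigma(\xi)\leq\tau\}$. On $B(0,2K)\setminus\mathcal G$ we have $|f|^n\leq e^{-1/(4\eta)}e^{-n\sigma^2/4}$, so this part of the integral is $O(\eta MK^d)$. Let $\mathcal G'$ be the $(c_1/2)$-neighborhood of $\mathcal G$. If $\operatorname{Vol}\mathcal G'\leq\eta K^d$, then $\mathcal G$ is covered by $C\eta K^d$ unit balls, and \eqref{mass} finishes the proof.

Suppose then that $\operatorname{Vol}\mathcal G'>\eta K^d$. A maximal $2$-separated subset of $\mathcal G$ has at least $c\eta K^d$ points. So two of them have a difference $h_0$ with
\[
2\leq|h_0|\leq C\eta^{-1/2},\qquad\sigma(h_0)\leq2\tau .
\]
The sets $\mathcal G'+j\lceil\eta^2K\rceil h_0$, $0\leq j\leq C/\eta$, all lie in $B(0,4K)$. Comparing volumes shows that two of them meet. Hence
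\[
j_1h_0=\xi-\xi'+\epsilon,\qquad\xi,\xi'\in\mathcal G,\quad|\epsilon|\leq c_1,
\]
for some integer $j_1\in[\eta^2K,K]$. Subadditivity gives $\sigma(\epsilon)\leq(2j_1+2)\tau$, so $|\epsilon|\leq Cj_1\tau$ by Lemma~\ref{l1}. Thus $h=h_0-\epsilon/j_1$ satisfies
\begin{equation}\label{period}
1\leq|h|\leq C\eta^{-1/2},\qquad\sigma(h)+\sigma(j_1h)\leq C\tau .
\end{equation}

By \eqref{sig} and \eqref{period}, there is a point $y_0$ such that $\ip h{Y-y_0}$ and $j_1\ip h{Y-y_0}$ both have mean square distance at most $C\tau^2$ from $2\pi\IZ$. Let $\mathcal A$ be the event that both distances are at most $1/(\eta R)$. Then $\P(\mathcal A^c)\leq C\eta$. On $\mathcal A$, write $\ip h{Y-y_0}\in t+2\pi\IZ$ with $|t|\leq1/(\eta R)$. Since $j_1|t|\leq1$, the distance of $j_1t$ from $2\pi\IZ$ is $j_1|t|$. So in fact $|t|\leq1/(\eta Rj_1)$. With $H=\lceil\eta^4K\rceil$, we conclude that
\begin{equation}\label{small}
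H|t|\leq2\eta/R\quad\text{on }\mathcal A .
\end{equation}

\emph{Step 4: averaging along $h$.}
Let $f_1$ and $\E_1$ denote the characteristic function of $Y$ and the expectation, both conditional on $\mathcal A$. Put $\sigma_1=(1-|f_1|^2)^{1/2}$. As $\eta$ is small, the conditional law has covariance at least $I_d/4$ and a bounded fourth moment. Hence \eqref{mass} holds for $\sigma_1$.

Condition on which summands fall outside $\mathcal A$ and on their values. This expresses $f^n$ as a mixture of functions
\[
\chi(\xi)=f_1(\xi)^me^{i\ip\xi y},\qquad0\leq m\leq n,\quad y\in\IR^d .
\]
The terms with $m<n/2$ have total weight at most $e^{-cn}\leq C\eta R^{-d}$ and can be discarded. Fix a term with $m\geq n/2$. We claim that, for some real $t_*$ independent of $\xi$ and $j$,
\begin{equation}\label{quasi}
|\chi(\xi+jh)-e^{ijt_*}\chi(\xi)|\leq C\eta\,e^{-n\sigma_1(\xi)^2/32},\qquad1\leq j\leq H .
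\end{equation}

Put $\bar t=t-\E_1t$ and $\gamma=4\eta/R$, so that $|j\bar t|\leq\gamma$ by \eqref{small}. Write $w_0=f_1(\xi)$, $s=\sigma_1(\xi)$ and $w_j=\E_1e^{i\ip\xi Y+ij\bar t}$. Then $f_1(\xi+jh)=e^{ij(\ip h{y_0}+\E_1t)}w_j$, and
\[
|w_j-w_0|=\big|\E_1(e^{i\ip\xi Y}-w_0)(e^{ij\bar t}-1)+w_0\E_1(e^{ij\bar t}-1)\big|\leq s\gamma+\gamma^2 .
\]
Both $|w_0|$ and $|w_j|$ are thus at most $1-s^2/4+2\gamma^2$. Consequently
\[
|w_j^m-w_0^m|\leq n(s\gamma+\gamma^2)e^{-ns^2/16+2n\gamma^2}\leq C\eta\,e^{-ns^2/32},
\]
which proves \eqref{quasi}.

Replace $\xi$ by $\xi+jh$ in $\int\hat F(R\xi)\chi(\xi)\beta(\xi)\,d\xi$ and average over $j$. We have $H|h|\leq\eta K$, so $\beta(\xi+jh)-\beta(\xi)=O(\eta)$. By \eqref{quasi}, \eqref{basic} and \eqref{mass},
\[
R^d\int\hat F(R\xi)\chi\beta\,d\xi=R^d\int\Big(\frac1H\sum_{j=1}^He^{ijt_*}\hat F(R(\xi+jh))\Big)\chi(\xi)\beta(\xi)\,d\xi+O(\eta MK^d).
\]
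The inner average is always $O(M)$. By \eqref{mass}, it remains to show that it is $O(\eta M)$ outside a set covered by $C\eta K^d$ unit balls.

\emph{Step 5: the exponential sum.}
For $\xi\in\IR^d$, let $s$ be the coordinate of $D^{-1}\xi$ in the direction of $D^{-1}h$, and let $w\geq0$ be the length of the orthogonal component. Then $N=|D^{-1}\xi|=\sqrt{s^2+w^2}$, and
\begin{equation}\label{fifth}
\partial_s^5N=15\,w^2s\,(3w^2-4s^2)\,N^{-9}.
\end{equation}
Each of the four sets $\{w=0\}$, $\{s=0\}$, $\{s=\pm\sqrt3w/2\}$ is the boundary of a convex set of $\xi$'s. Discard the points of $B(0,2K)$ within distance $2\eta K$ of these sets. By \eqref{convex}, the discarded points are covered by $C\eta K^d$ unit balls.

Let $\xi$ be a remaining point of the support of $\beta$, and let $|\xi'-\xi|\leq1$. By \eqref{trunc}, it suffices to prove
\begin{equation}\label{last}
\frac1H\sum_{j=1}^He^{ijt_*}\hat1_E(R(\xi'+jh))=O(\eta M).
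\end{equation}
The map $D^{-1}$ does not decrease distances. So at $\xi'$ the numbers $w$, $|s|$ and $|s\pm\sqrt3w/2|$ are at least $\eta K$, while $K/4\leq N\leq CK/\eta$. Along $\xi'+jh$, for real $j\in[0,H]$, the value of $w$ is constant and $s$ moves by at most $H|D^{-1}h|\leq C\eta^{5/2}K$. Hence $N$ and each linear factor in \eqref{fifth} change by a factor $1+O(\eta)$.

By \eqref{bessel}, \eqref{asym} and $aRN\geq1/\eta$, the bound \eqref{last} now follows from
\begin{equation}\label{sum}
\frac1H\Big|\sum_{j=1}^He^{i\phi(j)}\Big|\leq C\eta,\qquad\phi(j)=aR\,|D^{-1}(\xi'+jh)|+t'j,
\end{equation}
provided this holds uniformly in $t'\in\IR$. By \eqref{fifth}, $\lambda\leq|\phi^{(5)}|\leq C\lambda$ on $[0,H]$ for some $\lambda>0$. Using \eqref{range} and $1\leq|D^{-1}h|\leq C\eta^{-3/2}$, we find
\[
c\,\eta^2\rho\,\frac{(\eta K)^5}{(K/\eta)^9}\leq\lambda\leq C\eta^{-4}\rho\,\frac{\eta^{-15/2}}{K^4},
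\qquad\text{so}\qquad c\,\eta^{16}\leq\frac{\lambda K^4}\rho\leq C\eta^{-12}.
\]
Under the condition $\lambda\leq|\phi^{(5)}|\leq C\lambda$, van der Corput's fifth derivative test \citep[Theorem 5.13]{Ti} bounds the left side of \eqref{sum} by $C(\lambda^{1/30}+H^{-1/8}\lambda^{-1/30})$. This is at most
\[
C\big(\eta^{-12}\rho K^{-4}\big)^{1/30}+C\big(\eta^{-31}K^{1/4}/\rho\big)^{1/30}.
\]
For $d=2$ we have $\eta=\rho^{-0.006}$, $\rho K^{-4}\leq\rho^{-0.3}$ and $K^{1/4}/\rho\leq\rho^{-0.9}$. For $d=3$ we have $\eta=\rho^{-0.008}$, $\rho K^{-4}\leq\rho^{-0.9}$ and $K^{1/4}/\rho\leq\rho^{-0.8}$. In both cases $\rho K^{-4}\leq\eta^{42}$ and $K^{1/4}/\rho\leq\eta^{61}$. This proves \eqref{sum} and the lemma.
\end{proof}

\appendix
\section{Appendix}

\begin{proof}[Proof of Corollary \ref{c1}]
As in \citet*{FLS}, the term of order $n^{-1/2}$ cancels by symmetry. Let $\phi$ be the standard normal density. On $|y|\leq r_0R$, write $g_n=\phi e^{A+B}$ with $A$ odd and $B$ even. Taylor expansion of $\Gamma^*$ at $0$ gives
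\[
|A(y)|\leq C(|y|+|y|^3)/R,\qquad|B(y)|\leq C(|y|^2+|y|^4)/n .
\]
Since $|e^B\cosh A-1|\leq(A^2+|B|)\max(1,e^{B+|A|})$,
\[
\Big|\frac{g_n(y)+g_n(-y)}2-\phi(y)\Big|\leq(A^2+|B|)\max\{\phi(y),g_n(y),g_n(-y)\}.
\]
Integrate this over the symmetric set $\{|Dy|>x,\ |y|\leq r_0R\}$, with $x\leq\varepsilon n^{1/6}$. Where $|y|\leq4x+4$, both $A$ and $B$ are bounded, and the right side is at most $C(1+x^6)\phi(y)/n$. Elsewhere it is at most $C(1+|y|^6)e^{-|y|^2/4}/n$, whose integral over $|y|>4x+4$ is $O(e^{-2x^2}/n)$. Also $\P(|Z|>r_0R)=O(e^{-2x^2}/n)$, while $\P(|DZ|>x)\geq\P(|Z_1|>x)\geq ce^{-2x^2}$. Therefore
\[
\frac{\Psi_n(x)}{\P(|DZ|>x)}=1+O\Big(\frac{1+x^6}n\Big).
\]
Together with Theorem~\ref{t1}, this gives \eqref{gauss}.

If the third moments vanish, then $\nabla^3\Gamma^*(0)=0$ and $|A|+|B|\leq C(1+|y|^4)/n$. The same argument then gives the error $O((1+x^4)/n)$ for $x\leq\varepsilon n^{1/4}$.

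Finally, for $x\leq\varepsilon n^{1/6}$, \eqref{gauss} bounds the difference in \eqref{kol} by
\[
C\kappa\,\delta_n(0)(1+x)^6\,\P(|Z|>x)\leq C\kappa\,\delta_n(0).
\]
For larger $x$, monotonicity and \eqref{gauss} at $x=\varepsilon n^{1/6}$ show that both probabilities are at most $C\kappa\,\P(|Z|>\varepsilon n^{1/6})\leq C\kappa/n$.
\end{proof}

\end{document}
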